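\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{question}[theo]{Question}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OOO}{\mathcal{O}}
\newcommand{\XXX}{\mathcal{X}}
\newcommand{\LLL}{\mathcal{L}}
\newcommand{\III}{\mathcal{I}}
\newcommand{\RRR}{\mathcal{R}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\jj}{\mathsf{j}}
\newcommand{\EE}{\mathsf{E}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\EMPH}[1]{\medskip\noindent\textit{#1}.}
\numberwithin{equation}{section}

\title[Cubic waves outside a non-trapping obstacle]{Decay and scattering for the cubic wave equation outside a non-trapping obstacle}
\author{Claude}
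\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the defocusing cubic wave equation with Dirichlet condition outside an arbitrary non-trapping obstacle of $\RR^3$. We prove that the local energy of every finite energy solution is integrable in time and tends to zero, and that every solution with finite conformal energy scatters to a linear wave. No smallness, symmetry or star-shapedness is assumed.
\end{abstract}

\maketitle

\section{Introduction}
Let $\OOO\subset\RR^3$ be the closure of a nonempty bounded smooth open set, such that $\Omega=\RR^3\setminus\OOO$ is connected. This article is about real-valued solutions of
\begin{equation}\label{NLW}
\left\{\begin{aligned}
&\partial_t^2u-\Delta u+u^3=0\ \text{ in }\RR\times\Omega,\qquad u_{\restriction\RR\times\partial\Omega}=0,\\
&(u,\partial_tu)_{\restriction t=0}=(u_0,u_1)\in(\dot H^1_0\cap L^4)(\Omega)\times L^2(\Omega).
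\end{aligned}\right.
\end{equation}
We write $\vec u=(u,\partial_tu)$, $\Box=\partial_t^2-\Delta$ and $\Omega_R=\Omega\cap\{|x|<R\}$. The map $u\mapsto u^3$ is locally Lipschitz from $\dot H^1_0$ to $L^2$, and the energy
$$E(u)=\int_\Omega e(u)\,dx,\qquad e(u)=\frac12|\nabla u|^2+\frac12(\partial_tu)^2+\frac14u^4,$$
is conserved. All solutions are therefore global.

The obstacle is \emph{non-trapping} if, for every $R$, the generalized rays of \cite{MeSj} that start in $\Omega_R$ leave this set in a uniformly bounded time. For the linear equation, Morawetz \cite{Mo61} proved the decay of the local energy outside a star-shaped obstacle, and this was extended to all non-trapping obstacles in \cite{MoRaSt,MeSj,Me}. For large solutions of the nonlinear equation, decay and scattering go back to Strauss \cite{St}. The multipliers used there can accommodate a star-shaped obstacle. For a general one they produce a boundary term without a sign, and the microlocal substitutes of the linear theory are not compatible with a large nonlinear term. This leaves the following problem.

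\begin{question}
Do large solutions of a defocusing wave equation decay and scatter outside every non-trapping obstacle?
\end{question}

We give a positive answer for the cubic equation.

\begin{theo}\label{T:decay}
Assume that $\OOO$ is non-trapping and let $u$ be a solution of \eqref{NLW}. Then, for all $R>0$,
\begin{equation}\label{ILED}
\int_0^{\infty}\int_{\Omega_R}|\nabla_{t,x}u|^2+u^2\,dx\,dt<\infty,
\end{equation}
and
\begin{equation}\label{decay}
\lim_{t\to+\infty}\Big(\int_{\Omega_{t/2}}|\nabla_{t,x}u(t)|^2\,dx+\int_\Omega u(t)^4\,dx\Big)=0.
\end{equation}
\end{theo}

\begin{theo}\label{T:scatt}
Assume in addition that $\int_\Omega|x|^2e(u)(0,x)\,dx<\infty$. Then the quantity in \eqref{decay} is $O(t^{-2})$, and there is a finite energy solution $v$ of the linear wave equation in $\Omega$, with Dirichlet condition, such that
$$\|\vec u(t)-\vec v(t)\|_{\dot H^1\times L^2}=O(t^{-1/3}),\qquad t\to+\infty.$$
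\end{theo}

To our knowledge, scattering for all finite energy data is unknown for the cubic equation even without an obstacle. Our proof uses both that the nonlinearity is analytic and that it is energy-subcritical, and we make no claim about other powers.

Most earlier large data results in exterior domains concern the quintic equation. Scattering was proved outside star-shaped obstacles in \cite{BlSmSo}, for a class of illuminated obstacles in \cite{Ab}, and for radial Neumann waves outside a ball in \cite{DuLa}. Lafontaine and Laurent \cite{LaLa} recently studied scattering and profile decompositions outside weakly trapping obstacles. For subcritical nonlinearities that are compactly supported in space, the exterior of a convex obstacle is treated in \cite{BcDa}. We know of no earlier large data result for a pure power that covers all non-trapping obstacles.

Our approach shares a point of view with the work of Duyckaerts, Kenig and Merle \cite{DuKeMe} on the scattering profile for the energy-critical equation. One separates the energy that is radiated in the exterior of cones from the limiting objects that are not, and one eliminates the latter with the help of localized virial identities. In \cite{DuKeMe} these objects are profiles that follow the wave cone. Here they are solutions that stay near the obstacle. The virial identity describes them only at spatial infinity, and two unique continuation arguments are needed to finish.

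\medskip

The paper is organized as follows. Section \ref{S:prelim} contains preliminaries. In Section \ref{S:conf} we prove, by a virial identity whose cut-off follows a cone, that a solution which does not radiate is stationary at infinity to leading order. In Section \ref{S:meas} we consider invariant probability measures of the flow, and show that almost every solution is exactly stationary outside a ball. This is done in the spirit of the proofs by Kato and Agmon of the absence of embedded eigenvalues \cite{Ka,Ag}, with the generator of the flow in the role of the frequency; see \cite{AlScSh} for related results on linear waves. In Section \ref{S:analytic} we propagate this information up to the obstacle, using the time analyticity argument of Hale and Raugel \cite{HaRa} in the manner of Joly and Laurent \cite{JoLa}. It follows that the only invariant measure is the Dirac mass at $0$. Theorems \ref{T:decay} and \ref{T:scatt} are deduced from this in Section \ref{S:end}.

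\section{Preliminaries and notations}\label{S:prelim}
After a translation and a scaling, we can assume that $\OOO\subset\{|x|<1\}$ and that $0$ is an interior point of $\OOO$. We fix smooth functions $\chi,\theta:[0,\infty)\to[0,1]$ with
$$\chi=0\text{ on }[0,1],\quad\chi=1\text{ on }[2,\infty),\qquad\theta=1\text{ on }[0,\tfrac14],\quad\theta=0\text{ on }[\tfrac12,\infty).$$
We also fix a bound $E$ for the energy. Constants may depend on $\OOO$ and $E$.

\subsection{Linear wave equation}
Let $S(t)$ be the linear Dirichlet evolution in $\Omega$. We will use four known results.

\EMPH{Local energy decay \cite{MoRaSt,MeSj,Me}} For every $R$ there are $C_R,c_R>0$ such that, if $g\in\dot H^1_0\times L^2$ is supported in $\{|x|\le R\}$,
\begin{equation}\label{LED}
\|\vec S(t)g\|_{(H^1\times L^2)(\Omega_R)}\le C_Re^{-c_Rt}\|g\|_{\dot H^1\times L^2},\qquad t\ge0.
\end{equation}
This is the only consequence of the non-trapping assumption that we need.

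\EMPH{Strichartz estimate \cite{BuLePl,BlSmSo}} If $\Box v=F$ with Dirichlet condition, then
\begin{equation}\label{Str}
\|v\|_{L^5([0,1],L^{10}(\Omega_R))}\le C_R\Big(\|\vec v(0)\|_{(H^1\times L^2)(\Omega_{R+2})}+\|F\|_{L^1([0,1],L^2(\Omega_{R+2}))}\Big).
\end{equation}

\EMPH{Free waves \cite{Mo68,SmSo}} If $\Box v=0$ in $\RR\times\RR^3$, then
\begin{equation}\label{free}
\int_\RR\|\vec v(t)\|^2_{(H^1\times L^2)(\{|x|<2\})}\,dt\lesssim\|\vec v(0)\|^2_{\dot H^1\times L^2}.
\end{equation}

\EMPH{Unique continuation \cite{Ta,RoZu,Ho}} Let $V\in C^\infty(\RR\times\Omega)$ extend to a smooth function on $\{|\operatorname{Im}t|<c\}\times\Omega$ which is holomorphic in $t$. If $w\in C^\infty(\RR\times\Omega)$ solves $\Box w+Vw=0$ and vanishes on $\RR\times\Omega'$ for a nonempty open set $\Omega'\subset\Omega$, then $w\equiv0$. See also \cite[Section 3]{JoLa}.

\subsection{Three identities}
We extend a solution $u$ by $0$ in $\OOO$ and let
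$$z(t,r,\omega)=r\,u(t,r\omega),\qquad r>0,\ \omega\in S^2.$$
For $r>1$ it satisfies
\begin{equation}\label{eqz}
z_{tt}-z_{rr}-r^{-2}\Delta_\omega z+r^{-2}z^3=0.
\end{equation}
We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the scalar product of $L^2(S^2)$, and $\|\cdot\|_4$ for the norm of $L^4(S^2)$. Define the following functions of $(t,r)$:
$$\kk=\frac{\|z_t\|^2+\|z_r\|^2}2,\quad\pp=\frac1{r^2}\Big(\frac{\|\nabla_\omega z\|^2}2+\frac{\|z\|_4^4}4\Big),\quad\ee=\kk+\pp,\quad\jj=-\langle z_t,z_r\rangle.$$
Note that $|\jj|\le\kk$. Since $\ee=r^2\int_{S^2}e(u)\,d\omega+\frac12\partial_r(r\|u\|^2)$, we have $\int_0^\infty\ee\,dr=E(u)$. Let
$$\EE_R(t)=\int_0^R\ee(t,r)\,dr.$$
By Hardy's inequality applied to $z$,
\begin{equation}\label{Hardy}
\int_{\Omega_R}|\nabla_{t,x}u|^2+\frac{u^2}{|x|^2}\,dx\lesssim\EE_R(t),
\end{equation}
uniformly in $R$. Conversely, $\EE_2(t)\lesssim\|\vec u(t)\|^2_{(H^1\times L^2)(\Omega_2)}$.

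The following identities hold in the sense of distributions:
\begin{align}
\partial_t\ee+\partial_r\jj&=0,&&r>0,\label{I1}\\
\partial_t\jj+\partial_r(\kk-\pp)&=\frac2r\pp,&&r>1,\label{I2}\\
\partial_t\langle z,z_t\rangle-\partial_r\langle z,z_r\rangle&=\|z_t\|^2-\|z_r\|^2-\frac{\|\nabla_\omega z\|^2+\|z\|_4^4}{r^2},&&r>1.\label{I3}
\end{align}
The first one is the energy identity, to which the boundary does not contribute. The two others follow from \eqref{eqz}. They are justified by regularization, since $u^3\in L^\infty_tL^2_x$. By \eqref{I2}, a Lipschitz weight $m(t,r)$ that vanishes for $r\le1$ satisfies
\begin{equation}\label{Mor}
\frac d{dt}\int m\,\jj\,dr=\int m_t\,\jj+m_r\,\kk+\Big(\frac{2m}r-m_r\Big)\pp\,dr.
\end{equation}
Multipliers of this kind for $z=ru$ go back to \cite{Mo68}; see also \cite{DaRo,Sh}.

Finally, for $\rho\ge1$ we equip $A_\rho=[\rho,2\rho]\times S^2$ with the measure $r^{-1}dr\,d\omega$, and let
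$$[w]_\rho^2=\int_\rho^{2\rho}\big(\|rw_r\|^2+\|\nabla_\omega w\|^2+\|w\|^2\big)\frac{dr}r.$$
The Sobolev and trace inequalities give, uniformly in $\rho$,
\begin{equation}\label{Sob}
\|w\|_{L^6(A_\rho)}+\sup_{\rho\le r\le2\rho}\|w(r)\|_4\lesssim[w]_\rho.
\end{equation}

\section{Confined solutions and virial type identity}\label{S:conf}
\begin{defi}
A solution $u$ is \emph{confined} if, for each sign $\pm$, there exist $t_n\to\pm\infty$ and $R_n=o(|t_n|)$ such that $\int_{R_n}^\infty\ee(t_n,r)\,dr\to0$.
\end{defi}
This notion is invariant under time translation and time reversal. We denote by $\bar z(t,r)$ the mean of $z$ over $S^2$ and let $\zeta=z-\bar z$. In this section we prove:

\begin{prop}\label{P:tail}
There exist $\sigma\in(0,\frac14)$, $C>0$ and a nonincreasing function $\eps$ tending to $0$ at infinity, with the following property. If $u$ is confined and $E(u)\le E$, then for all $t,t'\in\RR$ and $\rho\ge1$,
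\begin{gather}
[z(t)]_\rho^2\le\eps(\rho),\label{T1}\\
[\zeta(t)]_\rho\le C\rho^{-\sigma},\label{T2}\\
|\bar z(t,\rho)-\bar z(t',\rho)|\le C\rho^{-\sigma}.\label{T3}
\end{gather}
\end{prop}

One cannot expect a power rate in \eqref{T1} from an argument at infinity, since \eqref{eqz} has stationary solutions that behave like $(2\log r)^{-1/2}$.

\begin{proof}
\EMPH{Step 1. The virial identity} Let $0<\delta\le\frac14$ and $L_0\ge4$. Define
$$\gamma(r)=\delta\,\theta(r/L_0)^2,\qquad G(r)=\exp\Big(-\int_r^\infty\gamma(r')\frac{dr'}{r'}\Big)\simeq\min\Big(\frac r{L_0},1\Big)^{\delta}.$$
For $t\ge0$, let $L=L_0+t/4$ and
$$m=\chi(r)\,G(r)\min\Big(\frac rL,1\Big)^2,\qquad q=\frac{\gamma m}r,\qquad M(t)=\int m\,\jj-q\langle z,z_t\rangle\,dr.$$
By \eqref{Mor} and \eqref{I3}, $M'(t)$ is the integral in $r$ of
\begin{multline*}
m_t\jj+m_r\kk+\Big(\frac{2m}r-m_r\Big)\pp+q\Big(\|z_r\|^2-\|z_t\|^2+\frac{\|\nabla_\omega z\|^2+\|z\|_4^4}{r^2}\Big)\\
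+q_r\langle z,z_r\rangle-q_t\langle z,z_t\rangle.
\end{multline*}
The region $r<2$ contributes $O(L_0^{-\delta}L^{-2})$. For $r>L$ the integrand is $2\pp/r$. For $2<r<L$ we have
$$m_r=(2+\gamma)\frac mr,\qquad|m_t|\le\frac m{2r},\qquad|q_r|+|q_t|\lesssim(\delta\gamma)^{1/2}\frac m{r^2}.$$
In this region the last two terms are thus bounded by $\frac m{4r}\kk+C_1\delta\gamma\frac m{r^3}\|z\|^2$, where $C_1$ is an absolute constant. Since $2+\gamma-\frac12-2\gamma-\frac14\ge1$, we obtain
\begin{equation}\label{vir}
M'\ge B+\int_2^L\frac{\gamma m}{r^3}\Big(\frac12\|\nabla_\omega z\|^2+\frac34\|z\|_4^4-C_1\delta\|z\|^2\Big)dr-CL_0^{-\delta}L^{-2},
\end{equation}
where
$$B(t)=\int_2^L\frac mr\,\kk\,dr+\int_L^\infty\frac2r\,\pp\,dr\ge0.$$

\EMPH{Step 2. Proof of \eqref{T1}} We have $\frac34\|z\|_4^4-C_1\delta\|z\|^2\ge-C\delta^2$, and
$$\int_2^L\frac{\gamma m}{r^3}\,dr=L^{-2}\int_2^LG'\,dr\le L^{-2}.$$
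Hence $M'\ge B-C(\delta^2+L_0^{-\delta})L^{-2}$. Along the sequence $t_n\to+\infty$ given by the definition of a confined solution,
$$|M(t_n)|\le\Big(\frac{R_n}{L(t_n)}\Big)^2E+\int_{R_n}^\infty\ee(t_n)\,dr+\frac{C(L_0)}{L(t_n)^2}\longrightarrow0.$$
Therefore
$$M(0)+\int_0^\infty B\,dt\lesssim\frac{\delta^2+L_0^{-\delta}}{L_0}.$$
The same inequality holds for $u(-t)$, and $M(0)$ changes sign under time reversal. We add the two inequalities, so that $M(0)$ disappears.

Let $\rho\ge16$. We use the result with $L_0=4\rho$ to bound $\kk$, and with $L_0=\rho/4$ to bound $\pp$. This gives
$$\int_{-\rho}^\rho\int_{\rho/2}^{4\rho}\ee\,dr\,dt\lesssim\delta^2+\rho^{-\delta}.$$
By \eqref{I1}, tested against a cut-off function at scale $\rho$, and by invariance under time translation,
\begin{equation}\label{tailE}
a(\rho):=\sup_t\rho\int_\rho^{2\rho}\ee(t)\,dr\lesssim\delta^2+\rho^{-\delta}.
\end{equation}
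The constant does not depend on $\delta$, and $[z(t)]_\rho^2\lesssim a(\rho)+a(\rho)^{1/2}$. Since $\delta$ is arbitrary, \eqref{T1} follows.

\EMPH{Step 3. Proof of \eqref{T2}} We now fix $\delta$ such that $C_1\delta\le1$. The function $\zeta$ solves
$$\zeta_{tt}-\zeta_{rr}-r^{-2}\Delta_\omega\zeta=-r^{-2}g,\qquad g=z^3-\overline{z^3}.$$
Let $\ee_\zeta\le\ee$ be the energy density of $\zeta$ without the quartic term, and let
$$b(\rho)=\sup_t\rho\int_\rho^{2\rho}\ee_\zeta(t)\,dr.$$
This is a bounded function by \eqref{tailE}. Since $\zeta$ has mean zero, $2\|\zeta\|^2\le\|\nabla_\omega\zeta\|^2$, and so $[\zeta]_\rho^2\lesssim b(\rho)$. By \eqref{Sob} and \eqref{T1},
$$\|g\|_{L^2(A_\rho)}\le\|z^3-\bar z^3\|_{L^2(A_\rho)}\lesssim\eps(\rho)\,b(\rho)^{1/2}.$$

We repeat Step 1 with $\zeta$ in place of $z$, omitting the quartic terms. The integral written in \eqref{vir} is now nonnegative, by the choice of $\delta$. There is one more term in $M'$, namely
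$$\int r^{-2}\langle g,m\zeta_r+q\zeta\rangle\,dr=O\Big(\sum_{\rho'}G(\rho')\min\Big(\frac{\rho'}L,1\Big)^2\,\frac{\eps(\rho')b(\rho')}{\rho'^2}\Big),$$
where $\rho'\ge1$ runs over dyadic numbers. We have
$$\int_0^\infty\min\Big(\frac{\rho'}L,1\Big)^2\frac{dt}{\rho'^2}\lesssim\frac1{\max(\rho',L_0)}.$$
The energy identity for $\zeta$ also has a source term, $-r^{-2}\langle g,\zeta_t\rangle$. Its integral over $[-\rho,\rho]\times[\rho',2\rho']$ is $O(\eps(\rho')b(\rho')/\rho)$ when $\rho'\simeq\rho$. Arguing as in Step 2, we obtain for all dyadic $\rho\ge1$
$$b(\rho)\lesssim\rho^{-\delta}+\sum_{\rho'}\min\Big(\frac{\rho'}\rho,\frac\rho{\rho'}\Big)^{\delta}\eps(\rho')\,b(\rho').$$
For $\Lambda\ge1$, the quantity $\beta=\sup_\rho\min(\rho,\Lambda)^{\delta/2}b(\rho)$ is finite. Splitting the sum at $\rho'=\rho_1$ gives $\beta\le C(\rho_1)+C\eps(\rho_1)\beta$. We fix $\rho_1$ large and let $\Lambda\to\infty$. This proves \eqref{T2} with $\sigma=\delta/4$.

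\EMPH{Step 4. Proof of \eqref{T3}} The mean $\bar z$ solves $\bar z_{tt}-\bar z_{rr}=-F$ for $r>1$, where $F=r^{-2}\,\overline{z^3}$. By \eqref{Sob}, \eqref{T1} and \eqref{T2},
$$|\bar z|^2\lesssim\eps(r),\qquad F=r^{-2}\big(\bar z^3+O(r^{-\sigma})\big).$$
By \eqref{tailE}, $\int_\rho^\infty\kk\,dr$ tends to $0$ as $\rho\to\infty$, uniformly in $t$. Thus $\bar z$ has no radiation in either time direction, and integration along the characteristics gives
$$(\bar z_t\mp\bar z_r)(t,r)=\pm\int_r^\infty F\big(t\pm(r'-r),r'\big)\,dr'.$$
In particular $|\bar z_t|\lesssim1/r$. Fix $h\in\RR$ and let $d(r)=\sup_t|\bar z(t+h,r)-\bar z(t,r)|$. Then $d(r)\lesssim|h|/r$. Integrating the formula for $\bar z_r$ from infinity, we obtain
$$d(r)\lesssim\int_r^\infty\int_{r'}^\infty\frac{\eps(s)d(s)+s^{-\sigma}}{s^2}\,ds\,dr'.$$
The finite quantity $\beta'=\sup_{r\ge R}r^\sigma d(r)$ therefore satisfies $\beta'\le C\eps(R)\beta'+C$, with $C$ independent of $h$. Taking $R$ large proves \eqref{T3}, since $\bar z$ is bounded for $1\le r\le R$.
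\end{proof}

\section{Invariant measures and unique continuation from infinity}\label{S:meas}
Let $\XXX$ be the set of solutions of \eqref{NLW} with energy at most $E$. We give it the topology of convergence in $C^0([-R,R],L^2(\Omega_R))$ for all $R$. Bounded families are precompact by Ascoli's theorem. A limit is a weak solution with energy at most $E$, and it is a solution in the usual sense because its cube belongs to $L^\infty_tL^2_x$. Thus $\XXX$ is a compact metrizable space, on which time translations define a continuous flow.

The goal of this section and the next one is the following rigidity statement.

\begin{prop}\label{P:rigid}
The only invariant Borel probability measure on $\XXX$ is the Dirac mass at $0$.
\end{prop}

It is sufficient to consider an ergodic measure $\mu$. In this section we prove:

\begin{prop}\label{P:outside}
There exists $R>0$ such that, for $\mu$-almost every $u$, $\partial_tu=0$ in $\RR\times\{|x|>R\}$.
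\end{prop}

\subsection{An equation in a Hilbert space}
By invariance and dominated convergence,
$$\int_\XXX\int_{\sqrt n}^\infty\ee(\pm n,r)\,dr\,d\mu=\int_\XXX\int_{\sqrt n}^\infty\ee(0,r)\,dr\,d\mu\longrightarrow0.$$
Extracting a subsequence that converges almost everywhere, we see that almost every $u$ is confined. Let $Z(r)=\int_\XXX\bar z(0,r)\,d\mu$. By the ergodic theorem and continuity in $r$, $Z(r)$ is the time average of $\bar z(t,r)$ for almost every $u$. Proposition \ref{P:tail} then gives, for almost every $u$ and all $t$,
\begin{equation}\label{Z}
Z(r)^2\lesssim\eps(r),\qquad\|z(t)-Z\|_{L^6(A_\rho)}\lesssim\rho^{-\sigma}.
\end{equation}

Let $\HH$ be the complex Hilbert space $L^2(\XXX,\mu;L^2(S^2))$, with norm $|\cdot|$. Time translations act on $\HH$ by a strongly continuous unitary group $e^{itD}$, which commutes with $\Delta_\omega$. Let $\Pi_n$ be the joint spectral projector on $\frac1n\le|D|\le n$ and on the spherical harmonics of degree at most $n$.

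Fix $h\in\RR$, and consider
$$w(r)=z(h,r,\cdot)-z(0,r,\cdot),$$
as a function of $u\in\XXX$, that is, as an element of $\HH$. It belongs to the range of $e^{ihD}-1$. It is therefore orthogonal to $\ker D$, and $\Pi_nw\to w$. The operator $iD$ acts on $w$ as $\partial_t$, so the energy bound shows that $w'$ and $Dw$ belong to $L^2((1,\infty),dr;\HH)$. By \eqref{eqz},
\begin{equation}\label{eqw}
\LLL\,\Pi_nw=\Pi_n(Vw)\quad\text{for }r>1,\qquad\LLL:=r^2(\partial_r^2+D^2)+\Delta_\omega,
\end{equation}
where $V=z(h)^2+z(h)z(0)+z(0)^2$. For $\kappa\in\RR$ we let
$$\|f\|_{(\kappa)}^2=\int_1^\infty r^{2\kappa}|f|^2\,\frac{dr}r,\qquad N_\kappa(f)=\|rf'\|_{(\kappa)}+\|\nabla_\omega f\|_{(\kappa)}+\|f\|_{(\kappa)}.$$
We apply H\"older's inequality, \eqref{Sob}, \eqref{T1} and \eqref{Z} on each dyadic set $A_\rho$, for fixed $u$, and then integrate with respect to $\mu$. This gives, for dyadic $R$,
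\begin{gather}
\|Vf\|_{(\kappa)}\le C\,2^{|\kappa|}\eps(R)\,N_\kappa(f)\quad\text{if }f=0\text{ for }r\le R,\label{V0}\\
\|(V-3Z^2)f\|_{(\kappa+\sigma)}\le C_\kappa N_\kappa(f).\label{V1}
\end{gather}
We will need a version of \eqref{V0} that is uniform in $\kappa$. For this, we apply the same argument to $r^\kappa f$ with weight $1$, and get
\begin{equation}\label{V2}
\|Vf\|_{(\kappa)}\le C\eps(R)\,N_0(r^\kappa f)\quad\text{if }f=0\text{ for }r\le R,
\end{equation}
with $C$ independent of $\kappa$.

\subsection{A Carleman estimate}
\begin{lemma}\label{L:Carl}
Let $\kappa\ge-\frac14$, $\kappa\notin\NN=\{0,1,\dots\}$. Let $f\in H^2_{\rm loc}((0,\infty);\Pi_n\HH)$ vanish for $r\le1$, and assume that $\|f\|_{(\kappa+1)}$, $\|f'\|_{(\kappa+1)}$ and $\|\LLL f\|_{(\kappa)}$ are finite. Then
$$N_0(r^\kappa f)+N_\kappa(f)\le\frac{C}{\operatorname{dist}(\kappa,\NN)}\|\LLL f\|_{(\kappa)},$$
where $C$ is an absolute constant.
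\end{lemma}

\begin{proof}
By orthogonality we can assume $\Delta_\omega f=-l(l+1)f$ with $l\in\NN$. Let $x=\log r$ and $y(x)=r^\kappa f(r)$. In this proof $\|\cdot\|$ is the norm of $L^2(\RR_x;\HH)$. We have
$$r^\kappa\LLL f=Py:=Hy-(2\kappa+1)y',\qquad H=\partial_x^2+(\kappa-l)(\kappa+l+1)+e^{2x}D^2.$$
Since $y$, $y'$ and $Py$ are square integrable, a cut-off at infinity reduces the proof to compactly supported $y$. An integration by parts gives
$$\|Py\|^2=\|Hy\|^2+(2\kappa+1)^2\|y'\|^2+2(2\kappa+1)\|e^xDy\|^2.$$
In particular $\|y'\|\lesssim\|Py\|$. Let $k=\kappa+l+1$. Pairing $Hy$ with $y$, we obtain
$$|\kappa-l|\,k\,\|y\|^2\le\|Hy\|\|y\|+\|y'\|^2+\|e^xDy\|^2\lesssim\|Py\|\|y\|+\frac{\|Py\|^2}{\kappa+1}.$$
Let $d=\operatorname{dist}(\kappa,\NN)$. Considering separately $l\le2\kappa+2$ and $l>2\kappa+2$, we see that $(\kappa+1)|\kappa-l|\gtrsim dk$. Hence
$$d\,k^2\|y\|^2\lesssim k\|y\|\|Py\|+\|Py\|^2,$$
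so that $k\|y\|\lesssim d^{-1}\|Py\|$. Both norms on the left-hand side of the lemma are bounded by a multiple of $\|y'\|+k\|y\|$, and the result follows.
\end{proof}

\subsection{Proof of Proposition \ref{P:outside}}
\EMPH{Step 1} We prove that $N_\kappa(w)<\infty$ for all $\kappa$. This holds for $\kappa<0$ by \eqref{T1}. It is thus sufficient to show that, if $\kappa\ge-\frac14$ is not an integer and $N_{\kappa-\sigma}(w)<\infty$, then $N_\kappa(w)<\infty$.

Let $g=(V-3Z^2)w$ and $w_n=\Pi_nw$. By \eqref{V1}, $\|g\|_{(\kappa)}<\infty$. The function $Z$ depends only on $r$, so it commutes with $\Pi_n$, and \eqref{eqw} becomes
$$\LLL w_n=3Z^2w_n+\Pi_ng.$$
Let $\phi=(|w_n'|^2+|Dw_n|^2)^{1/2}$. Since $|w_n|\le n|Dw_n|$, we have
$$|\phi'|\le|w_n''+D^2w_n|\le r^{-2}(C_n\phi+|g|).$$
Moreover $\phi\in L^2(dr)$, so that $\liminf_{r\to\infty}\phi(r)=0$. By Gronwall's lemma,
$$\phi(r)\le C_n'\int_r^\infty|g(s)|\,\frac{ds}{s^2}.$$
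As $\kappa+1>0$, Hardy's inequality shows that $\|w_n\|_{(\kappa+1)}$ and $\|w_n'\|_{(\kappa+1)}$ are finite.

We can thus apply Lemma \ref{L:Carl} to $f=\chi(r/R)w_n$. If $R$ is large, depending on $\kappa$ but not on $n$, the term $3Z^2f$ is absorbed thanks to \eqref{Z}. We obtain
$$N_\kappa\big(\chi(r/R)w_n\big)\le C_\kappa\|g\|_{(\kappa)}+C_{\kappa,R}\,N_{\kappa-\sigma}(w).$$
Letting $n\to\infty$ concludes Step 1.

\EMPH{Step 2} Let $\kappa\in\NN+\frac12$ and $f=\chi(r/R)w$. We apply Lemma \ref{L:Carl} to $\Pi_nf$, use \eqref{eqw} and \eqref{V2}, and let $n\to\infty$. This gives
$$N_0(r^\kappa f)\le C\eps(R)\,N_0(r^\kappa f)+C_R(2R)^\kappa,$$
with constants independent of $\kappa$ and $h$. The left-hand side is finite by Step 1. We fix $R$ such that $C\eps(R)\le\frac12$ and let $\kappa\to\infty$. It follows that $w(r)=0$ for $r>2R$. This holds for every rational $h$, and the proposition follows by continuity in time. \qed

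\section{Analyticity in time and rigidity}\label{S:analytic}
Proposition \ref{P:rigid} is a consequence of Proposition \ref{P:outside} and of the following result.

\begin{prop}\label{P:inside}
Let $u$ be a solution of \eqref{NLW} such that $\partial_tu=0$ in $\RR\times\{|x|>R\}$ for some $R>1$. Then $u\equiv0$.
\end{prop}

\begin{proof}
We denote by $L^q_{\rm ul}$ the space of functions of $t\in\RR$ that are bounded in $L^q([n,n+1])$ uniformly in $n$. We consider the complex Banach spaces
$$X=L^1_{\rm ul}(\RR,L^2(\Omega_R)),\qquad Y=L^3_{\rm ul}(\RR,L^6(\Omega_R)).$$
The product of three elements of $Y$ belongs to $X$, and $u\in Y$. Let $\varphi$ be a Schwartz function on $\RR$ with $\hat\varphi\in C_0^\infty$ and $\int\varphi=1$. For $N\ge1$, let $\varphi_N=N\varphi(N\cdot)$ and $Qv=v-\varphi_N*v$, where the convolution is in time.

\EMPH{Step 1} For $F\in X$, extended by $0$ outside $\Omega_R$, let
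$$\RRR F(t)=\int_{-\infty}^tS(t-t')(0,F(t'))\,dt'.$$
By \eqref{LED} and \eqref{Str},
$$\|\partial_t\RRR F\|_{L^\infty(\RR,L^2(\Omega_R))}+\|\RRR F\|_{L^5_{\rm ul}(\RR,L^{10}(\Omega_R))}\lesssim\|F\|_X.$$
We have $\|Qv\|_{L^\infty L^2}\lesssim N^{-1}\|\partial_tv\|_{L^\infty L^2}$ and $\|v\|_{L^6}\le\|v\|_{L^2}^{1/6}\|v\|_{L^{10}}^{5/6}$. Therefore
\begin{equation}\label{small}
\|Q\RRR F\|_Y\lesssim N^{-1/6}\|F\|_X.
\end{equation}

\EMPH{Step 2} We prove that $u$ is analytic in time. Write $u=u^\flat+u^\sharp$, where $u^\flat=\varphi_N*u$ and $u^\sharp=Qu$. By assumption, $u^\sharp$ and $Q(u^3)$ vanish for $|x|>R$. Furthermore, $u^\sharp$ is bounded in the energy space and $\Box u^\sharp=-Q(u^3)$. We write the Duhamel formula from a time $t_0$ and let $t_0\to-\infty$. By \eqref{LED},
\begin{equation}\label{fix}
u^\sharp=-Q\RRR\big((u^\flat+u^\sharp)^3\big)\quad\text{in }Y.
\end{equation}
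The map $\tau\mapsto u^\flat(\cdot+\tau)=\varphi_N(\cdot+\tau)*u$ is entire with values in $Y$. There is a constant $A$, independent of $N$, such that
$$\|u^\sharp\|_Y\le A,\qquad\|u^\flat(\cdot+\tau)\|_Y\le A\quad\text{for }|\tau|\le1/N.$$
By \eqref{small}, if $N$ is large and $|\tau|\le1/N$, the map
$$v\longmapsto-Q\RRR\big((u^\flat(\cdot+\tau)+v)^3\big)$$
is a contraction of the closed ball of radius $2A$ in $Y$. Its fixed point is a uniform limit of holomorphic functions of $\tau$, hence is holomorphic. By \eqref{fix}, it equals $u^\sharp(\cdot+\tau)$ when $\tau$ is real.

Cauchy's inequalities and the Sobolev inequality in time now give
$$\sup_t\|\partial_t^ku(t)\|_{L^6(\Omega_R)}\le C^{k+1}k!,\qquad k\ge0.$$
Since $u$ is independent of time for $|x|>R$, the map $t\mapsto u(t)\in L^6(\Omega)$ extends holomorphically to a strip around the real axis. The equation $\Delta u=\partial_t^2u+u^3$ holds in this strip. By interior elliptic regularity, $u$ is holomorphic there with values in $H^k_{\rm loc}(\Omega)$, for all $k$.

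\EMPH{Step 3} The smooth function $w=\partial_tu$ solves $\Box w+3u^2w=0$ and vanishes for $|x|>R$. By Step 2, the unique continuation theorem of Section \ref{S:prelim} applies, and $w\equiv0$. Thus $\Delta u=u^3$ with $u\in\dot H^1_0\cap L^4$. Multiplying by $u$ gives $\int_\Omega|\nabla u|^2+u^4=0$.
\end{proof}

\section{Decay of the local energy and end of the proof}\label{S:end}
Let $u$ be a solution with $E(u)\le E$.

\subsection{A conditional local energy estimate}
For $L\ge8$, we let $m_L=\chi(r)\min(r/L,1)$ and
$$\III_L(t)=\int_0^\infty(\ee-m_L\,\jj)\,dr.$$
Note that $\frac12\EE_{L/2}\le\III_L\le2E$. By \eqref{Mor}, $-\III_L'\ge L^{-1}(\EE_L-C\EE_2)$, with $C$ independent of $L$. Hence, for $T_0<T$,
\begin{equation}\label{MorL}
\int_{T_0}^T\EE_L\,dt\le L\,\III_L(T_0)+C\int_{T_0}^T\EE_2\,dt.
\end{equation}

\begin{lemma}\label{L:LED}
There exists $L\ge8$ such that, for all $T_0<T$,
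$$\int_{T_0}^T\EE_L\,dt\lesssim\III_L(T_0)+\mathcal N,\qquad\mathcal N=\sum_{n\ge0}\|u^3\|^2_{L^1(J_n,L^2(\Omega_L))},$$
where $J_n=[T_0+n,T_0+n+1]\cap[T_0,T]$.
\end{lemma}

\begin{proof}
We compare with the free equation, as in \cite{SmSo}. Let $v=\theta(r/L)u$. Then $\Box v=-\theta(r/L)u^3+F$, where $F$ is supported in $\{L/4\le|x|\le L/2\}$. By \eqref{Hardy},
$$\|F(t)\|_{L^2}^2\lesssim L^{-2}\EE_L(t),\qquad\|\vec v(T_0)\|^2_{\dot H^1\times L^2}\lesssim\III_L(T_0).$$
Let $v_0$ solve $\Box v_0=F$ in $[T_0,T]\times\RR^3$, with zero data at $T_0$. We cut $[T_0,T]$ into intervals of length at most $L$. By the strong Huygens principle, the part of $F$ that belongs to one interval influences $\{|x|<2\}$ only during a time $O(L)$. Hence, by \eqref{free} and the Cauchy--Schwarz inequality,
$$\int_{T_0}^T\|\vec v_0\|^2_{(H^1\times L^2)(\{|x|<2\})}\,dt\lesssim L\int_{T_0}^T\|F\|_{L^2}^2\,dt\lesssim\frac1L\int_{T_0}^T\EE_L\,dt.$$
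The function $v_1=v-\chi(r)v_0$ satisfies the Dirichlet condition and
$$\Box v_1=-\theta(r/L)u^3-[\Box,\chi]v_0,\qquad\vec v_1(T_0)=\vec v(T_0).$$
We use \eqref{LED} with $R=L$ for the data and the first source term, and with $R=2$ for the second source term. Since $u=v_1+\chi v_0$ in $\Omega_2$, we obtain
$$\int_{T_0}^T\EE_2\,dt\le C_L\big(\III_L(T_0)+\mathcal N\big)+\frac CL\int_{T_0}^T\EE_L\,dt,$$
with $C$ independent of $L$. We insert this in \eqref{MorL} and take $L$ large.
\end{proof}

From now on $L$ is given by Lemma \ref{L:LED}.

\subsection{Proof of Theorem \ref{T:decay}}
\EMPH{Step 1. Decay in average} By \eqref{Str}, $\XXX$ is bounded in $L^5([0,2],L^{10}(\Omega_L))$. By interpolation, the function
$$\Phi(U)=\|U^3\|^2_{L^1([0,2],L^2(\Omega_L))}$$
is continuous on $\XXX$. As $T\to\infty$, every weak limit of the probability measures $\frac1T\int_0^T\delta_{u(\cdot+t)}\,dt$ is invariant. By Proposition \ref{P:rigid},
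$$\lim_{T\to\infty}\frac1T\int_0^T\Phi(u(\cdot+t))\,dt=\Phi(0)=0.$$
Thus $\mathcal N=o(T)$ in Lemma \ref{L:LED} with $T_0=0$, and
\begin{equation}\label{average}
\int_0^T\EE_2\,dt=o(T).
\end{equation}

\EMPH{Step 2. Proof of \eqref{decay}} We use a dilation argument, as in \cite{BaSh,DuLa}. Let $T$ be large, $\Lambda=T+\sqrt T$ and $m=\chi(r)\min(r,\Lambda)$. By \eqref{Mor},
$$\frac d{dt}\int m\,\jj\,dr\ge\EE_\Lambda-C\EE_2.$$
By \eqref{I1} and $|\jj|\le\ee$, we have for $0\le t\le T$
$$E(u)-\EE_\Lambda(t)\le\int_{\sqrt T}^\infty\ee(0)\,dr=o(1).$$
Moreover $\int m\,\ee(0)\,dr=o(T)$, by dominated convergence. In view of \eqref{average},
$$\int m\,\jj(T)\,dr\ge T\,E(u)-o(T).$$
Since $\Lambda\int\ee\,dr=TE(u)+o(T)$, this means that
$$\int(\Lambda-m)\,\ee(T)\,dr+\int m\,(\ee-\jj)(T)\,dr=o(T).$$
Both integrands are nonnegative, and $\ee-\jj\ge\pp$. Therefore $\EE_{T/2}(T)\to0$ and $\int_{T/2}^\infty\pp(T)\,dr\to0$. Together with \eqref{Hardy}, this is \eqref{decay}.

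\EMPH{Step 3. Proof of \eqref{ILED}} By the Cauchy--Schwarz and Sobolev inequalities,
$$\mathcal N\lesssim\Big(\sup_{t\ge T_0}\EE_L(t)\Big)^2\int_{T_0}^T\EE_L\,dt.$$
By Step 2 this term can be absorbed in Lemma \ref{L:LED} when $T_0$ is large. Hence there exists $T_1$ such that
\begin{equation}\label{final}
\int_{T_0}^\infty\EE_L\,dt\lesssim\III_L(T_0),\qquad T_0\ge T_1.
\end{equation}
Using \eqref{MorL} with an arbitrary radius, we obtain \eqref{ILED}. \qed

\subsection{Proof of Theorem \ref{T:scatt}}
\EMPH{Step 1. The conformal energy is bounded} By the assumption and Hardy's inequality, $\int r^2\ee(0)\,dr<\infty$. By \eqref{I1}, this moment stays finite at all times. For $t\ge0$, let
$$K(t)=\int_0^\infty(t^2+r^2)\,\ee-2t\,r\chi\,\jj\,dr=\int_0^\infty(t-r)^2\ee+2tr(\ee-\chi\jj)\,dr.$$
By \eqref{I1} and \eqref{Mor},
$$\frac d{dt}\int r^2\ee\,dr=2\int r\,\jj\,dr,\qquad\frac d{dt}\int r\chi\,\jj\,dr=E(u)+O(\EE_2).$$
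Hence $|K'(t)|\lesssim(1+t)\EE_2(t)$. The second expression of $K$, together with $\pp\le\ee-\jj\le2\ee$, shows that
\begin{equation}\label{Klow}
\EE_{t/2}(t)+\III_L(t)+\int_0^\infty\pp(t)\,dr\lesssim\frac{K(t)}{t^2},\qquad t\ge2L.
\end{equation}
Combining these bounds with \eqref{final}, we get for large $T$
$$\sup_{T\le t\le2T}K(t)\le K(T)+CT\,\III_L(T)\le\Big(1+\frac CT\Big)K(T).$$
Iterating over dyadic $T$ shows that $K$ is bounded. By \eqref{Klow}, the quantity in \eqref{decay} is $O(t^{-2})$, and so is $\int\pp\,dr$.

\EMPH{Step 2. Scattering} Fix a large $t$. Let $X=\|u(t)\|^3_{L^6(\Omega)}$, which is bounded, and $\phi(r)=\|u(t,r\cdot)\|_4^4$. We have
$$r^2\phi(r)\le4\int_{|x|>r}|u|^3|\partial_ru|\,dx\lesssim X.$$
Since $u$ vanishes near the origin, we also have $\phi\lesssim X$. The Gagliardo--Nirenberg inequality on the sphere reads
$$\int_{S^2}u^6\,d\omega\lesssim\phi\,\|\nabla_\omega u\|^2+\phi^{3/2}.$$
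We multiply it by $r^2$ and integrate in $r$. Since $\pp=\frac12\|\nabla_\omega u\|^2+\frac14r^2\phi$, we obtain
$$X^2\lesssim\big(X+X^{1/2}\big)\int_0^\infty\pp\,dr\lesssim X^{1/2}\,t^{-2}.$$
Thus $\|u(t)^3\|_{L^2}=X\lesssim t^{-4/3}$, which is integrable at infinity. The solution $v$ of the linear equation with data
$$\vec v(0)=\vec u(0)-\int_0^\infty\vec S(-t)\big(0,u(t)^3\big)\,dt$$
satisfies
$$\|\vec u(t)-\vec v(t)\|_{\dot H^1\times L^2}\le\int_t^\infty\|u(t')^3\|_{L^2}\,dt'\lesssim t^{-1/3}.$$
This proves Theorem \ref{T:scatt}. \qed

\end{document}
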